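\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{defi}[tm]{Definition}
\newtheorem{rmk}[tm]{Remark}
\newcommand\R{\mathbb R}
\newcommand\ddb{i\partial\bar\partial}
\newcommand\cH{\mathcal H}
\newcommand\cO{\mathcal O}
\newcommand\tr{\operatorname{tr}}
\newcommand\rk{\operatorname{rk}}
\newcommand\codim{\operatorname{codim}}
\newcommand\pf{\noindent{\em Proof.} }
\newcommand\done{\hspace*{\fill}$\Box$\medskip}

\title{The Hard Lefschetz Theorem and semismall maps\\ without K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a nef class on an $n$-dimensional manifold of Fujiki's class $\mathcal C$ satisfies the Hard Lefschetz Theorem if and only if its numerical dimension on every subvariety $V$ is at least $2\dim V-n$. Such a class satisfies the Hodge-Riemann Bilinear Relations, even when the manifold has no K\"ahler class. We extend these results to products of nef classes. We prove that the intersection forms of every proper holomorphic semismall map from a complex manifold are definite, which answers a question of de Cataldo and Migliorini. In both settings the signs come from a signature formula which is invariant under blowing up.
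\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a compact complex manifold of dimension $n$. A class $\alpha\in H^2(X,\R)$ has {\em property HL} if $\alpha^r:H^{n-r}(X)\to H^{n+r}(X)$ is an isomorphism for every $r\geq0$. Suppose that $X$ is projective and that $\alpha$ is the class of a semiample line bundle. De Cataldo and Migliorini, \cite[2.2.7, 2.3.1]{dCM}, proved that $\alpha$ has property HL exactly when the bundle is {\em lef}, i.e.\ when the associated map is semismall, and that the Hodge-Riemann Bilinear Relations then hold. They deduced that the intersection forms on the fibers of a semismall map of projective varieties are definite.

Their signs are obtained by approximating $\alpha$ with K\"ahler classes, and they asked whether the forms remain definite for arbitrary proper holomorphic semismall maps, \cite[Question 2.4.6]{dCM}. In this paper we show that no K\"ahler class is needed, either globally or locally. We also replace semiampleness by nefness.

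\smallskip
Our first result is Theorem \ref{main}. Let $X$ be in Fujiki's class $\mathcal C$, i.e.\ bimeromorphic to a compact K\"ahler manifold, and let $\alpha$ be a nef $(1,1)$-class. Denote by $\nu(\alpha,V)$ its numerical dimension on a subvariety $V$. Then $\alpha$ has property HL {\em if and only if}
$$
\nu(\alpha,V)\geq 2\dim V-n\qquad\mbox{for every subvariety } V\subseteq X,
$$
and in this case {\em the Hodge-Riemann Bilinear Relations hold}. The theorem covers every nef and big class, and in particular every lef line bundle, on an arbitrary compact complex manifold.

\smallskip
A second result, Theorem \ref{supp}, determines which subvarieties support each step of the perverse filtration of an arbitrary nef class. It implies Theorem \ref{mixed}: the kernel of a product of nef classes comes, in every degree, from subvarieties on which some partial sum is too degenerate. When there are none, the mixed Hard Lefschetz Theorem and Hodge-Riemann Relations hold.

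\smallskip
The third result is Theorem \ref{index}. If $f:X\to Y$ is {\em any} proper holomorphic semismall map from a complex manifold of dimension $2m$, then the intersection form on the $m$-dimensional components of a fiber is $(-1)^m$-definite. This answers the question above. Non-degeneracy follows from Saito's Decomposition Theorem \cite{Sa} and Hironaka's Chow Lemma. What is new is the sign.

\medskip
Pulling back to a K\"ahler modification does not give these signs, since a pull-back need not be primitive for a K\"ahler class there. We prove instead, in Theorem \ref{sig}, that the signatures in question are alternating sums of ranks. Both sides of this identity change in the same way under a blow-up, so it descends from a K\"ahler model. Under the hypotheses above it forces definiteness. Signatures and Hodge-theoretic invariants are compared in a similar spirit in \cite{FPS}.

\medskip
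The theorem of \cite{dCM} was extended to products of semiample line bundles on projective manifolds by Hu, Shang and Xiao, \cite{HSX}, who expected an analytic version. Hu and Xiao, \cite{HX}, treated nef classes on tori. Hu, \cite{Hu}, described the first non-zero kernels of semiample products, and the kernel on $H^{1,1}$ of supercritical nef products, on projective manifolds. We use the Purity Theorem of \cite{CKS} to pass from one class to several, as he does; he credits a related criterion to Li and Zheng. The perverse filtration of a nef class is studied abstractly by Amini, Huh and Larson, \cite{AHL}. Other borrowed ideas are credited where they are used.

\smallskip
We do not treat nef classes on manifolds outside the class $\mathcal C$. A conjecture of Demailly and P\u aun, \cite{DP}, predicts that such manifolds carry no nef class with $\int_X\alpha^n>0$. We do not prove this conjecture.

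\medskip
\noindent{\bf Conventions.} Cohomology is real, and is complexified when Hodge types appear. Subvarieties are closed and irreducible. The signature of a form is the number of positive squares minus the number of negative ones. For $(1,1)$-forms $\gamma>0$ and $\omega\geq0$, we denote by $\tr_\gamma\omega$ the sum of the eigenvalues of $\omega$ with respect to $\gamma$. It is convex and decreasing in $\gamma$, it does not increase under restriction to a submanifold, and $\omega\leq(\tr_\gamma\omega)\gamma$.

\section{Signatures without K\"ahler metrics}

In this section we prove the signature formula. We treat compact manifolds and neighborhoods of compact fibers at the same time.

\subsection{K\"ahler models}

A {\em pair} $(M,E)$ is a complex manifold with a simple normal crossing divisor, possibly empty, whose components we denote by $E_i$. Put $E_I=\bigcap_{i\in I}E_i$ and $E_\emptyset=M$. An {\em admissible blow-up} $(\tilde M,\tilde E)\to(M,E)$ is the blow-up of a nowhere dense closed submanifold $C$ having normal crossings with $E$, where $\tilde E$ is the inverse image of $E\cup C$. We allow $C$ to be a divisor. Over a relatively compact open set, finitely many admissible blow-ups turn a non-zero coherent ideal into the ideal of a divisor supported on the boundary; see \cite{W}, also for embedded resolution.

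The following lemma is Demailly's regularization, \cite{D92}, with a trace bound. That Bergman kernels preserve such bounds was shown by Liu, \cite{Liu}. We include a proof, as we need a non-compact version.

\begin{lm}\label{reg}
Let $(M,E)$ be a pair, $\omega$ a Hermitian form and $S$ a closed positive $(1,1)$-current. Assume that $S\geq\gamma$ for a bounded measurable form $\gamma>0$ with $\tr_\gamma\omega\leq\tau$. Let $\tau'>\tau$ and let $M_0\subseteq M$ be open and relatively compact.

There are a finite sequence of admissible blow-ups $\pi:(M',E')\to(M_0,E\cap M_0)$, numbers $a_i>0$, and a K\"ahler form $\Omega$ in the class $\pi^*[S]-\sum a_i[E_i']$ with $\tr_\Omega\pi^*\omega\leq\tau'$.
\end{lm}
\pf
{\em Step 1.} Let $U\subseteq\mathbb C^n$ be a ball and $\omega_0=i\sum dz_j\wedge d\bar z_j$. Let $u$ be plurisubharmonic near $\bar U$, with $\ddb u\geq\gamma$ and $\tr_\gamma\omega_0\leq\tau$. Let $K_u(z)$ be the supremum of $|f(z)|^2$ over the holomorphic $f$ with $\|f\|^2:=\int_U|f|^2e^{-u}\leq1$. We claim that, where $K_u>0$, the form $\ddb\log K_u$ is positive and satisfies the same trace bound.

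Convolution preserves the bound. The kernels of the convolutions of $u$ decrease to $K_u$, and by Montel's Theorem they converge with all derivatives. So we may assume that $u$ is smooth. Choose unitary coordinates centered at the given point, in which the complex Hessian of $\log K_u$ at $0$ is diagonal, with entries $b_j$. The extremal function $f$ at $0$ has norm one and is orthogonal to the holomorphic functions vanishing at $0$. Computing $K_u$ with an orthonormal basis containing $f$ and $z_jf/\|z_jf\|$ gives $b_j\geq\|z_jf\|^{-2}$.

The function $\bar z_jf$ is orthogonal to all square integrable holomorphic functions, so it is the minimal solution of $\bar\partial v=f\,d\bar z_j$. H\"ormander's estimate, \cite[VIII.6.1]{D}, gives $\|z_jf\|^2\leq\int u^{j\bar j}|f|^2e^{-u}$, where $(u^{j\bar l})$ is the inverse Hessian. Hence $\sum1/b_j\leq\tau$.

\smallskip
{\em Step 2.} Write $S=\theta+\ddb\varphi$ with $\theta$ smooth. Cover $\bar M_0$ by finitely many coordinate balls $U_l$. We choose them so that, near $\bar U_l$, we have $\theta=\ddb h_l$ and $\omega_l\leq\omega\leq(1+\varepsilon)\omega_l$, with $\omega_l$ Euclidean. Choose $\chi_l\in C_c^\infty(U_l)$ with $\sum\chi_l^2=1$ near $\bar M_0$. For a positive integer $k$, put $u_l=k(h_l+\varphi)$ and $Q_l=e^{-kh_l}K_{u_l}$.

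We claim that $Q_l\leq CQ_{l'}$ at the points $x$ of ${\rm supp}\,\chi_l\cap{\rm supp}\,\chi_{l'}$, with $C$ independent of $k$. On a ball of fixed radius around $x$, write $h_{l'}-h_l=2\,{\rm Re}\,g$ with $g$ holomorphic, and let $\chi$ be a cut-off function supported there and equal to $1$ near $x$. Let $f$ have norm one on $U_l$. Solve $\bar\partial v=fe^{kg}\bar\partial\chi$ on $U_{l'}$ with the weight $u_{l'}+|z|^2+2n\log|z-x|$. Then $v(x)=0$, and $\chi fe^{kg}-v$ is holomorphic, with norm bounded independently of $k$ and $x$. The claim follows.

\smallskip
{\em Step 3.} Put $\psi=k^{-1}\log\sum\chi_l^2Q_l$. Away from the zeros of the $Q_l$, put $p_l=\chi_l^2Q_l/\sum\chi_{l'}^2Q_{l'}$. By Step 2, $p_l\leq C\chi_l^2$. Convexity of $\log\sum\exp$ gives
$$
\theta+\ddb\psi\ \geq\ \frac1k\sum_{\chi_l\neq0}p_l\left(\ddb\log K_{u_l}+\ddb\log\chi_l^2\right)\ \geq\ \gamma'-\frac{C'}{k}\,\omega .
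$$
Here $\gamma'=k^{-1}\sum p_l\,\ddb\log K_{u_l}$, and $\tr_{\gamma'}\omega\leq(1+\varepsilon)\tau$ by Step 1. For $\varepsilon$ small and $k$ large, the left-hand side therefore satisfies the trace bound with a constant $\tau''<\tau'$.

\smallskip
{\em Step 4.} The functions of an orthonormal basis defining $K_{u_l}$ generate the coherent multiplier ideal of $k\varphi$; see \cite{D92}. Choose $\pi$, over a neighborhood of $\bar M_0$, so that this ideal becomes $\cO(-F)$. If $s$ is a local equation of $F$, then each $Q_l\circ\pi$ is $|s|^2$ times a smooth positive function. Thus $\Omega_0=\pi^*(\theta+\ddb\psi)-(2\pi/k)[F]$ is smooth, and $\pi^*\omega\leq\tau''\Omega_0$.

Since $\pi$ is a composition of blow-ups, there is a form $\kappa$ in a class $-\sum c_i[E_i']$, with all $c_i>0$ small, such that $\pi^*\omega+\kappa>0$ over $\bar M_0$. For small $t>0$ we have $\Omega:=\Omega_0+t\kappa>(1-t\tau'')\Omega_0$, and $\Omega$ has the required properties.
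\done

\begin{defi}{\rm
A {\em Fujiki germ} $(M,Z)$ is a complex manifold $M$ with a compact subset $Z$, subject to two conditions. The set $Z$ is the common zero set of finitely many holomorphic functions, and a neighborhood of $Z$ is the image of a K\"ahler manifold under a proper holomorphic map. We shrink $M$ around $Z$ freely. If $Z=M$ is connected, we call $M$ a {\em Fujiki manifold}.}
\end{defi}

Closed submanifolds and blow-ups of Fujiki germs are Fujiki germs, and resolutions of subvarieties of Fujiki manifolds are Fujiki manifolds. This follows by resolving inverse images in the K\"ahler manifold.

\begin{cor}\label{model}
Let $(M,Z)$ be a Fujiki germ and $(M,E)$ be a pair. After shrinking, a finite sequence of admissible blow-ups makes $M$ K\"ahler.
\end{cor}
\pf
We may assume that $M$ is connected and that $g:K\to M$ is proper and surjective, with $(K,\kappa)$ connected K\"ahler and $\dim K=\dim M+e$. The function $g_*\kappa^e$ is a positive constant. On compact sets $\kappa\geq c\,g^*\omega$, so the closed current $g_*\kappa^{e+1}$ dominates a positive multiple of $\omega$ there. Apply Lemma \ref{reg}.
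\done

Thus Fujiki manifolds are exactly the manifolds of class $\mathcal C$, and they have a functorial Hodge decomposition, \cite{DGMS}. A class in $H^{1,1}(M,\R)$ is {\em nef} if it has a representative $\geq-\varepsilon\omega$ for every $\varepsilon>0$. Pull-backs of nef classes are nef. On a K\"ahler manifold, nef classes are the limits of K\"ahler classes.

\subsection{Hodge-Lefschetz modules}

A {\em module of dimension $m$} is a sum $B=\bigoplus_{k=0}^{2m}B^k$ of real Hodge structures of weight $k$, with a graded-symmetric perfect pairing $(\ ,\ )$ which pairs $B^{p,q}$ with $B^{m-p,m-q}$. An {\em operator} on $B$ is a real self-adjoint endomorphism of type $(1,1)$. Put
$$
\epsilon_{p,q}=i^{p-q}(-1)^{(p+q)(p+q-1)/2},\qquad\mbox{so that }\ \epsilon_{p-1,q-1}=-\epsilon_{p,q}.
$$
An operator $L$ has {\em property HL} if $L^l:B^{m-l}\to B^{m+l}$ is bijective for all $l\geq 0$. It {\em polarizes} $B$ if, in addition, $\epsilon_{p,q}(L^lx,\bar x)>0$ for all non-zero $x\in B^{p,q}\cap\ker L^{l+1}$, where $p+q=m-l$. In this case the Lefschetz Decomposition shows that, for $p+q=m$, the signature of $\epsilon_{p,q}(x,\bar y)$ on $B^{p,q}$ is
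\begin{equation}\label{hi}
\sum_{i\in\mathbb Z}(-1)^i\dim B^{p+i,q+i}.
\end{equation}

We shall use the {\em Descent Lemma}, \cite[1.16]{CKS}, \cite[Theorem 3.2]{Ca}. Suppose that $L$ polarizes $B$, that the operator $T$ commutes with $L$, and that $T+\lambda L$ has property HL for all $\lambda>0$. Then $L$ polarizes $B/\ker T$, viewed as a module of dimension $m-1$ with the pairing $(x,Ty)$.

The next lemma is proved by factoring a Lefschetz operator through modules of smaller dimension, in the manner of Elias and Williamson, \cite{EW}.

\begin{lm}\label{nefop}
Let $B_1,B_2$ be modules of dimensions $m$ and $m-1$. Assume that both carry commuting operators $L,N$ such that $\lambda L+\mu N$ polarizes them whenever $\lambda>0$ and $\mu\geq0$. Let $d:B_1\to B_2$ be a real map of type $(0,0)$ commuting with $L$ and $N$, and let $\delta$ be its transpose. Put $T=N+\delta d$ and assume that $dT=0$.

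Then $T+\lambda L$ polarizes $B_1$ for every $\lambda>0$.
\end{lm}
\pf
We use induction on $m$, the case $m=0$ being trivial. Put $L'=N+\lambda L$ and $\mathcal L=T+\lambda L=L'+\delta d$. By the Descent Lemma, the modules $B_i/\ker L'$ satisfy our hypotheses. Hence $\mathcal L$ polarizes $B_1/\ker L'$.

Suppose that $0\neq x\in B_1^{p,q}$, where $p+q=m-l$ and $l\geq1$, and that $\mathcal L^lx=0$. The image of $x$ in $B_1/\ker L'$ is non-zero and primitive for $\mathcal L$. Since $d\mathcal L=\lambda Ld$, the class $dx$ is primitive for $L$. Therefore
$$
0=\epsilon_{p,q}(\mathcal L^lx,\bar x)=\epsilon_{p,q}(L'\mathcal L^{l-1}x,\bar x)+\lambda^{l-1}\epsilon_{p,q}(L^{l-1}dx,d\bar x)>0,
$$
a contradiction. So $T+\lambda L$ has property HL for all $\lambda>0$. The signatures on the primitive spaces are then independent of $\lambda$, and letting $\lambda\to\infty$ shows that they are those of $L$.
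\done

\subsection{The signature formula}

Let $(M,Z)$ be a Fujiki germ of dimension $n$. The groups $H^k_Z(M)=H^k(M,M\setminus Z)$ carry the intersection pairing $\int_Mxy$. Let $A^{p,q}(M,Z)\subseteq H^{p+q}_Z(M,\mathbb C)$ be the span of the Gysin images
$$
g_*H^{p-c,q-c}(Y),\qquad c=n-\dim Y,
$$
where $g:Y\to Z$ runs over all holomorphic maps from Fujiki manifolds. If $Z=M$, then $A^{p,q}=H^{p,q}(M)$.

\begin{lm}\label{lift}
Let $g:Y\to M$ and $g':Y'\to M$ be holomorphic, where $Y$ is a finite union of Fujiki manifolds, $Y'$ is a Fujiki manifold and $g'(Y')\subseteq g(Y)$. Then $g'_*=g_*u$, as maps to cohomology with supports in $g(Y)$. Here $u:H^*(Y')\to H^*(Y)$ is a homogeneous $H^*(M)$-linear map which respects Hodge types up to a twist.

In particular, $A^{p,q}$ is spanned by the images from any one such $Y$ mapping onto $Z$.
\end{lm}
\pf
Let $(Y'',\kappa)$ be a K\"ahler resolution of a component of $Y\times_MY'$ which maps onto $Y'$. Let $v$ and $v'$ be its maps to $Y$ and $Y'$, and put $e=\dim Y''-\dim Y'$. Take $u(y)=v_*(\kappa^ev'^*y)$, divided by the positive number $v'_*\kappa^e$.
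\done

The spaces $A^{*,*}$ are clearly preserved by proper push-forward, by first Chern classes of line bundles, and by pull-back to projective bundles. They are also preserved by restriction to a smooth divisor $F$. Indeed, if $g(Y)\subseteq F$, then $g_*y$ restricts to $g_*(y\,g^*[F])$. Otherwise it restricts to the sum, with multiplicities, of the images of the restrictions of $y$ to resolutions of the components of $g^*F$.

Let $\pi:\tilde M\to M$ be the blow-up of a submanifold $C$ of codimension $c$, and put $\tilde Z=\pi^{-1}Z$. Let $\jmath:F\to\tilde M$ be the exceptional divisor, $\varpi:F\to C$ the projection and $\xi=-\jmath^*[F]$.

\begin{lm}\label{blow}
The map $(x,(y_s))\mapsto\pi^*x+\sum_s\jmath_*(\xi^{s-1}\varpi^*y_s)$ is an isomorphism
$$
A^{p,q}(M,Z)\oplus\bigoplus_{s=1}^{c-1}A^{p-s,q-s}(C,Z\cap C)\longrightarrow A^{p,q}(\tilde M,\tilde Z).
$$
\end{lm}
\pf
The analogous statement for cohomology with supports is standard. Let $z\in A^{p,q}(\tilde M,\tilde Z)$ have components $(x,(y_s))$. Then $x=\pi_*z$ lies in $A^{p,q}(M,Z)$. The classes $\varpi_*(\xi^l\jmath^*z)$, $0\leq l\leq c-2$, determine the $y_s$ through a triangular system. Its coefficients are the operators $\varpi_*\xi^i\varpi^*$, which preserve $A^{*,*}$. Hence the $y_s$ lie in $A^{*,*}$.

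Conversely, $\jmath_*\xi^{s-1}\varpi^*$ preserves $A^{*,*}$. By Lemma \ref{lift}, every $x\in A^{p,q}(M,Z)$ is $\pi_*z$ for some $z\in A^{p,q}(\tilde M,\tilde Z)$. By the first part, $\pi^*x$ lies in $A^{p,q}(\tilde M,\tilde Z)$.
\done

Let $\Pi$ be a product of $r\geq0$ nef classes, where $r=0$ and $\Pi=1$ unless $Z=M$. Let $p+q+r=n$. Denote by $\sigma^{p,q}(M)$ the signature of the Hermitian form $\epsilon_{p,q}\int_M\Pi x\bar y$ on $A^{p,q}$. Denote by $\rk^{p,q}_i(M)$ the rank of the pairing $\int_M\Pi x\bar y$ between $A^{p+i,q+i}$ and $A^{p-i,q-i}$.

\begin{tm}\label{sig}
For every Fujiki germ,
$$
\sigma^{p,q}(M)=\sum_{i\in\mathbb Z}(-1)^i\rk_i^{p,q}(M).
$$
\end{tm}
\pf
We use induction on $n$. Both sides are additive over connected components.

\smallskip
{\em Invariance under blowing up.} In Lemma \ref{blow}, the first summand is orthogonal to the others. The pairing between the summands $s$ and $s'$ is
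$$
-\int_C\Pi\,\varpi_*(\xi^{s+s'-1})\,y\,\bar y'.
$$
It is zero if $s+s'<c$, and it equals $-\int_C\Pi y\bar y'$ if $s+s'=c$. A class in the radical of the pairing of $C$ lies in the radical of all these pairings, because $\varpi_*\xi^i\varpi^*$ preserves $A^{*,*}$. Modulo these radicals, the pairing is block anti-triangular, with perfect pairings on the anti-diagonal.

Consequently the ranks of the anti-diagonal blocks add up. Moreover, the summands with $s<c/2$ span an isotropic subspace, so only the block $s=c/2$ contributes to the signature. The left-hand side therefore increases by $0$ if $c$ is odd, and by
$$
(-1)^{c/2+1}\sigma^{p-c/2,q-c/2}(C)
$$
if $c$ is even. Let $R(u)$ be the rank of the pairing of $C$ between $A^{p+u,q+u}$ and the space of complementary type. The right-hand side increases by
$$
\sum_i(-1)^i\sum_{s=1}^{c-1}R(i-s)=\Big(\sum_{s=1}^{c-1}(-1)^s\Big)\sum_u(-1)^uR(u).
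$$
This is $0$ if $c$ is odd, and it is $(-1)^{c/2+1}\sum_i(-1)^i\rk_i^{p-c/2,q-c/2}(C)$ if $c$ is even. By induction the two increments agree. Hence the formula holds for $M$ if and only if it holds for $\tilde M$.

By Corollary \ref{model} and principalization, we may now assume that $M$ is connected, with a K\"ahler class $L$, and that one of the following two cases occurs.

\smallskip
{\em The case $Z=M$.} Apply the Descent Lemma $r$ times. It shows that $L$ polarizes $H^*(M)/\ker\Pi$, and the formula is (\ref{hi}).

\smallskip
{\em The case in which the functions defining $Z$ generate $\cO(-D)$, where $D=\sum a_iF_i$ has simple normal crossing support $Z$.} Put $B_1=\bigoplus H^*(F_i)$ and $B_2=\bigoplus_{i<j}H^*(F_i\cap F_j)$. The class $N=-[D]$ is nef on each $F_i$, since $\cO(-D)$ is generated by global sections. Let $\iota_i:F_i\to M$ be the inclusions, and set
$$
\Gamma x=\sum_i\sqrt{a_i}\,\iota_{i*}x_i\in H^*_Z(M),\qquad (dx)_{ij}=\big(\sqrt{a_i}\,x_j-\sqrt{a_j}\,x_i\big)|_{F_i\cap F_j}.
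$$
Expanding both terms gives
$$
(dx,dy)+\int_M\Gamma x\,\Gamma y=\sum_i\int_{F_i}[D]\,x_iy_i .
$$
Thus $T=N+\delta d$ satisfies $(x,Ty)=-\int_M\Gamma x\,\Gamma y$. In other words $(Ty)_i=-\sqrt{a_i}\,\iota_i^*\Gamma y$, and so $dT=0$.

By Lemma \ref{nefop} and the Descent Lemma, $L$ polarizes $B_1/\ker T$, a module of dimension $n-2$. By Lemma \ref{lift}, $\Gamma B_1^{p-1,q-1}=A^{p,q}$. Finally, $\epsilon_{p-1,q-1}(x,T\bar y)=\epsilon_{p,q}\int_M\Gamma x\,\overline{\Gamma y}$. The formula is again (\ref{hi}).
\done

\begin{cor}\label{hr}
Let $X$ be a Fujiki manifold of dimension $n$, $\Pi$ a product of $n-p-q$ nef classes, and $\eta$ a nef class. Assume that $\Pi$ is injective on $H^{p-i,q-i}(X)$ for $i\geq0$, and that $\Pi\eta^2$ is injective on these spaces for $i\geq1$.

Then $\epsilon_{p,q}\int_X\Pi x\bar y$ is positive definite on $H^{p,q}(X)\cap\ker\Pi\eta$.
\end{cor}
\pf
Put $h_i=h^{p-i,q-i}(X)$. By Theorem \ref{sig}, the form of $\Pi$ on $H^{p,q}$ has signature $h_0-2h_1+2h_2-\cdots$. Likewise the form of $\Pi\eta^2$ on $H^{p-1,q-1}$ has signature $h_1-2h_2+\cdots$. The second form is non-degenerate, so there is an orthogonal decomposition
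$$
H^{p,q}=(H^{p,q}\cap\ker\Pi\eta)\oplus\eta H^{p-1,q-1}.
$$
On the last summand the first form is the negative of the second. Hence the signature on the kernel is the sum of the two signatures. This sum is $h_0-h_1$, the dimension of the kernel.
\done

\section{The Hard Lefschetz Theorem on Fujiki manifolds}

In this section we characterize the nef classes with property HL. There are no hyperplane sections to induct on, and in general no map attached to the class. We use an induction on the centers of blow-ups instead. It rests on a vanishing theorem for the graded pieces of the perverse filtration.

\subsection{Numerically lef classes}

Let $X$ be a Fujiki manifold of dimension $n$ and $\alpha$ a nef class. For a subvariety $V$, with a resolution $i_V:\tilde V\to X$, put
$$
\nu(V)=\nu(\alpha,V)=\max\{e\,|\ i_V^*\alpha^e\neq0\},\qquad\mu(V)=2\dim V-\nu(V).
$$
These numbers do not depend on the resolution. If $\tilde V$ has a K\"ahler class $\kappa$, then $\int_{\tilde V}\alpha^e\kappa^{\dim V-e}>0$ for $e\leq\nu(V)$, because $\alpha^e$ contains a positive current.

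\begin{defi}{\rm
The nef class $\alpha$ is {\em numerically lef} if $\mu(V)\leq n$ for every subvariety $V\subseteq X$.}
\end{defi}

If $\alpha$ is the pull-back of a K\"ahler class by a map $f$, then $\nu(V)=\dim f(V)$. In this case $\alpha$ is numerically lef exactly when $f$ is semismall.

\begin{tm}\label{main}
Let $\alpha$ be a nef class on a Fujiki manifold $X$. The following are equivalent.

a) The class $\alpha$ is numerically lef.

b) The class $\alpha$ has property HL.

c) The class $\alpha$ polarizes $H^*(X)$, i.e.\ it satisfies both the Hard Lefschetz Theorem and the Hodge-Riemann Bilinear Relations.
\end{tm}

\begin{rmk}{\rm
A compact complex manifold with a big class, i.e.\ with a K\"ahler current, is Fujiki by Lemma \ref{reg}. One with a lef line bundle is Moishezon, hence Fujiki. So the theorem applies to nef and big classes, and to lef line bundles, on all compact complex manifolds.}
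\end{rmk}

The proof of Theorem \ref{main} is in \S\ref{proof}.

\subsection{The perverse filtration of a nef class}

Let $M$ be a compact complex manifold of dimension $m$ with a class $\alpha\in H^2(M)$. The graded $\R[\alpha]$-module $H^*(M)$ is a direct sum of {\em strings}, i.e.\ of cyclic modules. A string with degrees $k,k+2,\ldots,k+2l$ has {\em center} $k+l$. Let $P_j(M)$ be the sum of the strings of center at most $j$, and put $G^j(M)=P_j/P_{j-1}$.

There is no non-zero homomorphism of degree $0$ from a string to a string of larger center. Hence $P_j$ is canonical, and a homomorphism $u$ of degree $e$ maps $P_j$ to $P_{j+e}$. It induces a map $G(u):G^j\to G^{j+e}$. This applies to pull-backs, Gysin maps and cup products. Note that $G(\alpha)=0$, since $\alpha$ preserves $P_j$.

Poincar\'e Duality pairs $P_j$ trivially with $P_{2m-j-1}$, and $G^j$ perfectly with $G^{2m-j}$. The class $\alpha$ has property HL if and only if $G^j=0$ for $j\neq m$. If $M$ is connected, the string through $H^0(M)$ has center $\nu(M)$. Dually, the string through $H^{2m}(M)$ has center $\mu(M)$.

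\medskip
Assume now that $\alpha$ is nef and that $\Omega$ is a K\"ahler class. The Relative Hard Lefschetz Theorem states that $G(\Omega)^s:G^{m-s}\to G^{m+s}$ is bijective for all $s\geq0$. It goes back to Cattani and Kaplan; see \cite[Theorem 1.7]{AHL}, applied to the modules $\bigoplus_iH^{p+i,q+i}$.

Identify $H^*(M)$ with $G=\bigoplus G^j$ by a decomposition into strings. Let $g_t$ act by $t^{(j-k)/2}$ on the part of degree $k$ of $G^j$. For a homomorphism $u$ as above, $g_tug_t^{-1}\to G(u)$ as $t\to\infty$. Let $\Lambda_t$ and $\langle\ ,\ \rangle_t$ be the dual Lefschetz operator and the Hodge inner product of the K\"ahler class $L_t=\Omega+t\alpha$.

\begin{lm}\label{limit}
As $t\to\infty$, the operators $g_t\Lambda_tg_t^{-1}$ converge to an operator $\Lambda_\infty$ with $[G(\Omega),\Lambda_\infty]=j-m$ on $G^j$. The inner products $\langle g_t^{-1}x,g_t^{-1}y\rangle_t$ converge to a positive definite inner product for which the $G^j$ are mutually orthogonal.
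\end{lm}
\pf
We have $g_tL_tg_t^{-1}\to G(\Omega)+N$, where $N$ is the action of $\alpha$ within each $G^j$. The commuting operators $G(\Omega)$ and $N$ have property HL for the gradings $j-m$ and $k-j$, respectively. They therefore extend to commuting actions of $\mathfrak{sl}_2$, and their sum has property HL for the grading $k-m$. The dual Lefschetz operator depends continuously on an operator with property HL. This proves the first assertion.

The Hodge star $*_t$ is the product of $e^{L_t}e^{-\Lambda_t}e^{L_t}$, the Weil operator, and signs depending on the degree. Hence $g_t*_tg_t^{-1}$ converges to an invertible operator, which maps $G^j$ to $G^{2m-j}$. The pairings $\int g_t^{-1}x\cdot g_t^{-1}y$ converge to the perfect pairing between $G^j$ and $G^{2m-j}$. So the inner products converge to a non-degenerate form for which the $G^j$ are orthogonal. It is positive semidefinite, hence positive definite.
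\done

\subsection{A vanishing theorem}

Let $(M,E)$ be a compact pair with a class $\alpha$. Denote by $\cH^{a,j}(M,E)$ the cohomology in degree $a$ of the complex
$$
G^j(M)\longrightarrow\bigoplus_{|I|=1}G^j(E_I)\longrightarrow\bigoplus_{|I|=2}G^j(E_I)\longrightarrow\cdots,
$$
whose differentials are the alternating sums of restrictions. This is the functor $G^j$ applied to the weight complex of Gillet and Soul\'e, \cite{GS}.

For the center $C$ of an admissible blow-up, define $\cH^{a,j}(C,E\cap C)$ in the same way from the manifolds $E_I\cap C$. Suppose that $C$ is connected. If $C\subseteq E_i$ for some $i$, the terms $I$ and $I\cup\{i\}$ cancel and these groups vanish. Otherwise they are the groups of the pair $(C,E|_C)$.

\begin{lm}\label{les}
For an admissible blow-up there is a long exact sequence
$$
\cH^{a,j}(\tilde M,\tilde E)\to\cH^{a,j}(M,E)\to\cH^{a,j}(C,E\cap C)\to\cH^{a+1,j}(\tilde M,\tilde E).
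$$
Every element of $\cH^{0,j}(\tilde M,\tilde E)$ is the pull-back of an element of $\cH^{0,j}(M,E)$.
\end{lm}
\pf
Let $F$ be the exceptional divisor, and let $E_I'$ be the intersection of the strict transforms of the $E_i$, $i\in I$. In local coordinates one sees that $E_I'$ is the blow-up of $E_I$ along $E_I\cap C$; it is empty over the components of $E_I$ contained in $C$. The sequence
$$
0\to H^*(E_I)\to H^*(E_I')\oplus H^*(E_I\cap C)\to H^*(E_I'\cap F)\to0
$$
is exact, and it splits as a sequence of $\R[\alpha]$-modules by push-forward. Hence it stays exact after applying $G^j$.

Filtering by $|I|$, we find that pull-back is a quasi-isomorphism from the total complex of $G^j(E_\bullet)\to G^j(E_\bullet\cap C)$ to the total complex of $G^j(E'_\bullet)\to G^j(E'_\bullet\cap F)$. The latter is the complex of $(\tilde M,\tilde E)$. Both assertions follow.
\done

The next proof is a Bochner argument on the weight complex, in the spirit of \cite{Sa} and \cite{GN}. The trace condition is the one familiar from the $J$-equation, \cite{Ch}.

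\begin{pr}\label{boch}
Let $(M,E)$ be a compact pair of dimension $n$, $\alpha$ a nef class and $q\geq0$ an integer. Assume that there are a K\"ahler form $\Omega$ and a smooth closed form $\omega\geq0$ with
$$
[\Omega]=b\alpha+[\omega]-\sum a_i[E_i],\qquad b\geq0,\quad a_i>0,\qquad\max\tr_\Omega\omega<q+1.
$$
Then $\cH^{a,j}(M,E)=0$ for $a+j>n+q$.
\end{pr}
\pf
Fix $\tau$ with $\max\tr_\Omega\omega<\tau<q+1$. Since $\alpha$ is nef, for every $t>0$ the class $L=[\Omega]+t\alpha$ contains a K\"ahler form $\Omega_t$ with $\tr_{\Omega_t}\omega\leq\tau$. We use this form on all the $E_I$, write $\Lambda=\Lambda_t$, and denote adjoints by $\dagger$.

For the inclusion $\iota$ of a smooth divisor we have, on cohomology,
\begin{equation}\label{ki}
(\iota_*)^\dagger=[\iota^*,\Lambda],\qquad(\iota^*)^\dagger=[\Lambda,\iota_*].
\end{equation}
To see this, let $x$ be harmonic. Along the divisor write $x=x_0+e^1\wedge x_1+e^2\wedge x_2+e^1\wedge e^2\wedge x_3$, where $e^1,e^2$ is an oriented orthonormal conormal frame and the $x_i$ are tangential. Then $\iota^*(*x)=*x_3$ and $x_3=\iota^*\Lambda x-\Lambda\iota^*x$. For $y$ harmonic on the divisor, $\langle\iota_*y,x\rangle=\int y\wedge\iota^*(*x)=\langle y,x_3\rangle$. This is the first identity. Its adjoint is $\iota_*=[L,(\iota^*)^\dagger]$. The map $(\iota^*)^\dagger$ commutes with $\Lambda$ and lowers the eigenvalue of $[L,\Lambda]$ by one, so bracketing with $\Lambda$ gives the second identity.

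On $\bigoplus_IH^*(E_I)$, let $d$ be the alternating sum of restrictions, with the restriction to $E_i$ multiplied by $\sqrt{a_i}$. This rescaling does not change the complex up to isomorphism. Let $\delta$ be the transposed sum of Gysin maps, and put $D=\sum a_i[E_i]$. In $d\delta+\delta d$ the mixed terms cancel by transversality, so $d\delta+\delta d=D$. By (\ref{ki}), $d^\dagger=[\Lambda,\delta]$ and $\delta^\dagger=-[\Lambda,d]$. Therefore
$$
dd^\dagger+d^\dagger d=\delta\delta^\dagger+\delta^\dagger\delta+[-D,\Lambda]\ \geq\ [\Omega-b\alpha-\omega,\Lambda].
$$

For a harmonic form $x$, the number $\langle[\omega,\Lambda]x,x\rangle$ is the integral of the corresponding pointwise expression. If $\lambda_i\geq0$ are the eigenvalues of $\omega$ on $E_I$, the pointwise commutator has eigenvalues $\sum_{i\in J}\lambda_i+\sum_{i\in J'}\lambda_i-\sum_i\lambda_i\leq\tau$. Hence
$$
\|dx\|_t^2+\|d^\dagger x\|_t^2\geq\langle[\Omega-b\alpha,\Lambda_t]x,x\rangle_t-\tau\|x\|_t^2 .
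$$
Conjugate by $g_t$ and let $t\to\infty$. By Lemma \ref{limit}, and because $G(\alpha)=0$, we obtain for $x\in\bigoplus_{|I|=a}G^j(E_I)$
$$
\|G(d)x\|^2+\|G(d)^\dagger x\|^2\geq(j-(n-a)-\tau)\,\|x\|^2 .
$$
The coefficient is positive when $a+j>n+q$, so there are no harmonic elements in this range.
\done

We now produce the metrics. The argument adapts Lamari's use of duality, \cite{La}, and Chiose's use of the Calabi-Yau Theorem, \cite{Chi}.

\begin{pr}\label{pos}
Let $(M,E)$ be a pair, with $M$ a Fujiki manifold of dimension $n>0$, and let $\alpha$ be nef. After finitely many admissible blow-ups, the hypotheses of Proposition \ref{boch} hold with $q=n-\nu(M)$.
\end{pr}
\pf
By Corollary \ref{model} we may assume that $M$ has a K\"ahler form $\omega$. By Lemma \ref{reg} it suffices to find $b\geq0$ and a closed current $S$ in $b\alpha+[\omega]$ such that $S\geq\gamma$, where $\gamma>0$ is bounded and measurable and $\tr_\gamma\omega\leq q+\frac12$. If $q=n$, take $S=\omega$. Assume that $q<n$.

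\smallskip
{\em An estimate.} Let $\Theta$ be a smooth strictly positive $(n-1,n-1)$-form with $\partial\bar\partial\Theta=0$ and $\int\omega\wedge\Theta=1$. At each point choose an $\omega$-unitary frame in which $\gamma\wedge\Theta=\sum\theta_i\gamma_{i\bar i}\,\omega^n$ for all $\gamma$, with $\theta_1\geq\cdots\geq\theta_n>0$. Put $\varepsilon=\int\alpha\wedge\Theta\geq0$. We claim that
\begin{equation}\label{est}
\int\theta_{q+1}\,\omega^n\leq C(\varepsilon+t)\,t^{-q/(q+1)}\qquad\mbox{for }0<t\leq1,
\end{equation}
with $C$ independent of $\Theta$ and $t$.

Choose a smooth function $h$ with $\theta_{q+1}/2\leq h\leq\theta_{q+1}$. Put $I=\int h\omega^n$ and $v=\int(\alpha+t\omega)^n$, so that $v\geq ct^q$ for some $c>0$. By Yau's Theorem, \cite{Y}, there is a K\"ahler form $\eta$ in $\alpha+t[\omega]$ with $\eta^n=(vh/I)\,\omega^n$. Let $\lambda_1\leq\cdots\leq\lambda_n$ be its eigenvalues, and put $\sigma=\lambda_{q+2}\cdots\lambda_n$.

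Any $q+1$ diagonal entries of $\eta$ have sum at least $\lambda_1+\cdots+\lambda_{q+1}$. Hence $\int h\lambda_{q+1}\omega^n\leq\int\eta\wedge\Theta=\varepsilon+t$. Moreover $\int\sigma\omega^n\leq\binom n{q+1}\int\eta^{n-q-1}\omega^{q+1}\leq C'$, and $\lambda_{q+1}^{q+1}\sigma\geq vh/I$. H\"older's inequality gives
$$
C'(\varepsilon+t)^{q+1}\geq\Big(\int\big((h\lambda_{q+1})^{q+1}\sigma\big)^{\frac1{q+2}}\omega^n\Big)^{q+2}\geq vI^{q+1}.
$$
This proves (\ref{est}).

\smallskip
{\em Duality.} Choose $0<\beta<1<\beta'$ with $q/\beta+(n-q)/\beta'\leq q+\frac12$. Let $\mathcal K$ be the set of measurable forms $0<\gamma\leq\beta'\omega$ with $\tr_\gamma\omega\leq q+\frac12$. It is convex and weakly compact. Choose $t\leq1$ with $n\beta'Ct^{1/(q+1)}\leq1-\beta$, and put $b=n\beta'Ct^{-q/(q+1)}$.

Given $\Theta$ as above, let $\gamma\in\mathcal K$ be diagonal in a measurable choice of the frames, with $q$ entries $\beta$ followed by $n-q$ entries $\beta'$. By (\ref{est}),
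\begin{equation}\label{dual}
\int\gamma\wedge\Theta\leq\beta+n\beta'\int\theta_{q+1}\omega^n\leq1+b\varepsilon=\int(b\alpha+\omega)\wedge\Theta .
\end{equation}

Let $\mathcal P$ be the cone of sums of a positive $(1,1)$-current and an $\ddb$-exact one. It is weakly closed, since pairing with $\omega^{n-1}$ bounds the mass of the positive part. Let $\theta$ be a smooth form in $b\alpha+[\omega]$, and suppose that $\theta-\mathcal K$ does not meet $\mathcal P$. The Hahn-Banach Theorem gives a smooth $\Theta\geq0$ with $\partial\bar\partial\Theta=0$ and $\sup_{\gamma\in\mathcal K}\int(\theta-\gamma)\wedge\Theta<0$. After adding a small multiple of $\omega^{n-1}$ and normalizing, this contradicts (\ref{dual}). Hence $S$ exists.
\done

\begin{tm}\label{van}
Let $(M,E)$ be a pair, with $M$ a Fujiki manifold, and let $\alpha$ be nef. Put $\mu(M,E)=\max\{\mu(V)\,|\ V\not\subseteq E\}$. Then
$$
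\cH^{a,j}(M,E)=0\qquad\mbox{for }a+j>\mu(M,E).
$$
\end{tm}
\pf
We use induction on $\dim M$, the case of a point being trivial. Take the blow-ups of Proposition \ref{pos}, with connected centers. For the last pair, Proposition \ref{boch} gives the vanishing when $a+j>\mu(M)$, and $\mu(M)\leq\mu(M,E)$.

The number $\mu(M,E)$ does not increase under an admissible blow-up. A center contained in the boundary has zero groups. Any other center defines a pair of smaller dimension and no larger $\mu$, to which the induction hypothesis applies. By Lemma \ref{les}, the vanishing descends through each blow-up.
\done

\subsection{Proof of Theorem \ref{main}}\label{proof}

On a non-K\"ahler manifold the class of a subvariety may vanish, so the argument of \cite[2.2.7]{dCM} does not show that b) implies a). We need the following fact.

\begin{pr}\label{indep}
Let $\alpha$ be a nef class on a Fujiki manifold $X$, and put $\mu_0=\max_V\mu(V)$. The classes of the subvarieties $V$ with $\mu(V)=\mu_0$ are linearly independent and lie in $P_{2n-\mu_0}(X)$. In particular, $\mu_0$ is the largest $j$ with $G^j(X)\neq0$.
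\end{pr}
\pf
We have $1\in P_{\nu(V)}(\tilde V)$, so $[V]\in P_{\nu(V)+2\codim V}=P_{2n-\mu(V)}$.

For the independence, it suffices to consider distinct $V_1,\ldots,V_s$ of the same dimension $p<n$. Take an embedded resolution $(M,E)\to(X,\emptyset)$ by admissible blow-ups. We may assume that the strict transforms $C_i$ are smooth, disjoint and not contained in $E$, and that they have normal crossings with $E$. Blow up their union. By Theorem \ref{van}, $\cH^{1,\mu_0}(\tilde M,\tilde E)=0$. By Lemma \ref{les}, the map
$$
\cH^{0,\mu_0}(M,E)\longrightarrow\bigoplus_i\cH^{0,\mu_0}(C_i,E|_{C_i})
$$
is onto.

The string through $H^{2p}(C_i)$ has center $\mu_0$, and $H^{2p}(E\cap C_i)=0$. So the target, in degree $2p$, is $\bigoplus_iH^{2p}(C_i)$. By Lemma \ref{les} again, every element of the source is pulled back from $G^{\mu_0}(X)$. Hence there are classes in $H^{2p}(X)$ with arbitrarily prescribed integrals over the $V_i$, and the $[V_i]$ are independent.

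Finally, $G^j(X)=0$ for $j>\mu_0$ by Theorem \ref{van} with $E=\emptyset$. Since $P_{2n-\mu_0}\neq0$, duality gives $G^{\mu_0}(X)\neq0$.
\done

We now prove Theorem \ref{main}. By duality, $\alpha$ has property HL if and only if $G^j(X)=0$ for all $j>n$. By Proposition \ref{indep}, this means that $\mu_0\leq n$. So a) and b) are equivalent. Assume b). Corollary \ref{hr}, with $\Pi=\alpha^{n-p-q}$ and $\eta=\alpha$, gives c). That c) implies b) is trivial.
\done

\subsection{Supports and products}

\begin{lm}\label{fin}
For every $j$, the set of subvarieties $V\subseteq X$ with $\mu(V)\geq j$ has finitely many maximal elements.
\end{lm}
\pf
By induction on the dimension, it suffices to show the following: every subvariety $W$ of positive dimension has a proper closed analytic subset $W'$ such that $\mu(V)\leq\mu(W)$ whenever $V\subseteq W$ and $V\not\subseteq W'$.

Apply Proposition \ref{pos} to a resolution of $W$, with $q=\dim W-\nu(W)$. Let $W'$ contain the image of the boundary, and the locus over which the resulting model is not isomorphic to $W$. Let $V'$ be the strict transform of $V$. Put $p=\dim V$, $e=\nu(V)$ and $s=p-e$. We show that $s\leq q$, which is enough, and we may assume that $s\geq1$.

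With the notation of the proof of Proposition \ref{boch}, $p\int_{V'}\omega\,\Omega_t^{p-1}\leq\tau\int_{V'}\Omega_t^p$. The coefficients of the leading power $t^e$ give
$$
s\int_{V'}\alpha^e\omega\,\Omega^{s-1}\leq\tau\int_{V'}\alpha^e\Omega^s .
$$
On the other hand, $\alpha^{e+1}$ vanishes on a resolution of $V'$, and $D$ restricts to an effective divisor there. Hence $0<\int_{V'}\alpha^e\Omega^s\leq\int_{V'}\alpha^e\omega\,\Omega^{s-1}$. It follows that $s\leq\tau<q+1$.
\done

\begin{tm}\label{supp}
Let $\alpha$ be a nef class on a Fujiki manifold $X$. For every $j$,
$$
P_j(X)=\sum_V\,i_{V*}P_{j-2\codim V}(\tilde V),
$$
where $V$ runs over the finitely many maximal subvarieties with $\nu(\alpha,V)+2\codim V\leq j$.
\end{tm}
\pf
The inclusion $\supseteq$ is functoriality. The condition on $V$ means that $\mu(V)\geq2n-j$. Let $Z$ be the union of these subvarieties, which is closed by Lemma \ref{fin}. We may assume that $Z\neq X$. Take a modification $\pi:M\to X$ which is an isomorphism outside $Z$, and such that $E=\pi^{-1}Z$ is a simple normal crossing divisor. Then $\mu(M,E)<2n-j$.

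By Theorem \ref{van}, $G^l(M)\to\bigoplus G^l(E_i)$ is injective for $l\geq2n-j$. Dually, the Gysin map $\bigoplus G^{l-2}(E_i)\to G^l(M)$ is surjective for $l\leq j$. By induction on $l$, the space $P_j(M)$ is the image of $\bigoplus P_{j-2}(E_i)$. Since $\pi_*\pi^*$ is the identity, $P_j(X)=\pi_*P_j(M)$.

Each $E_i$ maps into one of the $V$. By Lemma \ref{lift}, its Gysin map factors through a homomorphism $H^*(E_i)\to H^*(\tilde V)$ of degree $2-2\codim V$. This proves the inclusion $\subseteq$.
\done

\begin{tm}\label{mixed}
Let $\alpha_1,\ldots,\alpha_r$ be nef classes on a Fujiki manifold $X$ of dimension $n$. Put $\Pi=\alpha_1\cdots\alpha_r$ and $\alpha_I=\sum_{i\in I}\alpha_i$. Fix $k$, and call a subvariety $V$ {\em deficient} if $2\codim V\leq k$ and
$$
\nu(\alpha_I,V)+2\codim V<k+|I|\qquad\mbox{for some non-empty }I\subseteq\{1,\ldots,r\}.
$$

a) The kernel of $\Pi$ on $H^k(X)$ is contained in the sum of the spaces $i_{V*}H^{k-2\codim V}(\tilde V)$, with $V$ deficient.

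b) Assume that $k+r=n$ and that no subvariety is deficient. Then $\Pi:H^k(X)\to H^{2n-k}(X)$ is an isomorphism.

c) In the situation of b), let $\eta$ be nef with $\nu(\eta,V)+2\codim V\geq k$ for all $V$. Then $\epsilon_{p,q}\int_X\Pi x\bar y$ is positive definite on $H^{p,q}(X)\cap\ker\Pi\eta$ for $p+q=k$.
\end{tm}
\pf
We claim that
\begin{equation}\label{ker}
H^k(X)\cap\ker\Pi\subseteq\sum_{I\neq\emptyset}P^{\alpha_I}_{k+|I|-1}(X),
\end{equation}
where the superscript indicates the class which defines the filtration. By pulling back and pushing forward, we may assume that $X$ has a K\"ahler class $\kappa$.

The classes $\kappa+\sum y_i\alpha_i$, $y_i>0$, are K\"ahler. Hence $z\mapsto\exp(i\kappa+\sum z_i\alpha_i)F$ is a nilpotent orbit of polarized real Hodge structures on $H^*(X)$, where $F^p=\bigoplus_{b\leq n-p}H^{a,b}$; see \cite[\S3]{Ca}. The weight filtration $W$ of $\alpha=\sum\alpha_i$, centered at $0$, is given by $W_l\cap H^k=P^\alpha_{k+l}\cap H^k$. Write $\alpha^J=\prod_{i\in J}\alpha_i$. The Purity Theorem, \cite[1.13]{CKS}, states that every cohomology class of degree $a$ of the Koszul complex $\bigoplus_{|J|=a}\alpha^JH^*(X)$ has a representative in $\bigoplus\alpha^JW_a$.

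Let $\Pi_i$ be the product with $\alpha_i$ omitted, and let $\Pi x=0$. Apply the Purity Theorem to the cocycle $(\Pi_1x,0,\ldots,0)$, which has degree $r-1$. Absorbing signs, we find $w_i\in W_{r-1}$ and $y_{il}=-y_{li}$ such that
$$
\delta_{1i}x-w_i-\sum_ly_{il}\in\ker\Pi_i\qquad\mbox{for all }i.
$$
Summing over $i$ gives $x\in W_{r-1}+\sum_i\ker\Pi_i$. All these subspaces are graded, so (\ref{ker}) follows by induction on $r$.

Now a) follows from Theorem \ref{supp}, and b) follows from a). In the situation of c), no subvariety is deficient for $\Pi$ in degrees at most $k$. None is deficient for $\Pi\eta^2$ in degrees at most $k-2$, since adding a nef class does not decrease $\nu$. So a) verifies the hypotheses of Corollary \ref{hr}.
\done

\section{The topology of semismall maps}

We now draw the consequences for intersection forms. The first is global and requires no map. The second is local and requires no compactness.

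\subsection{The Hodge Index Theorem for numerically lef classes}

\begin{cor}
Let $\alpha$ be a numerically lef class on a Fujiki manifold of dimension $n$. For each $c$, there are at most $h^{c,c}-h^{c-1,c-1}$ subvarieties $V_i$ of codimension $c\leq n/2$ with $\nu(\alpha,V_i)=n-2c$. The matrix $(-1)^c\int_X\alpha^{n-2c}[V_i][V_j]$ is positive definite.
\end{cor}
\pf
The classes $[V_i]$ are killed by $\alpha^{n-2c+1}$, so they are primitive. They are linearly independent by Proposition \ref{indep}. Apply Theorem \ref{main}.
\done

\subsection{The Hodge Index Theorem for arbitrary semismall maps}

\begin{pr}\label{semi}
Let $(M,Z)$ be a Fujiki germ of dimension $2m$ with $\dim Z\leq m$. The intersection form on $H^{2m}_Z(M)$, multiplied by $(-1)^m$, is positive semidefinite.
\end{pr}
\pf
The group $H^k_Z(M)=H_{4m-k}(Z)$ vanishes for $k<2m$. For $k=2m$ it has as a basis the $m$-dimensional components of $Z$, so its complexification is $A^{m,m}$. Hence $\rk_i^{m,m}=0$ for $i\neq0$. By Theorem \ref{sig}, the form multiplied by $\epsilon_{m,m}=(-1)^m$ has signature equal to its rank.
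\done

\begin{tm}\label{index}
Let $f:X\to Y$ be a proper holomorphic semismall map from a complex manifold of dimension $2m$ to a complex space, and let $y\in Y$. Let $Z_1,\ldots,Z_s$ be the $m$-dimensional irreducible components of $Z=f^{-1}(y)$. Then the matrix $(-1)^m(Z_i\cdot Z_j)$ is positive definite.
\end{tm}
\pf
Shrink $Y$ to a closed subspace of a ball, and consider the Stein factorization $X\to Y'\to Y$. Since $f$ is generically finite, $X\to Y'$ is a proper modification. By Hironaka's Chow Lemma, \cite[Corollary 2]{Hi}, it is dominated by a locally finite sequence of blow-ups of $Y'$. After resolving and shrinking $Y$, we obtain a modification $\pi:X'\to X$ such that $X'$ is smooth and $g=f\pi$ is projective. Shrinking again, we may assume that $X'$ is K\"ahler. Hence $(X,Z)$ is a Fujiki germ, and the matrix is positive semidefinite by Proposition \ref{semi}.

It remains to prove that the form is non-degenerate. The complex $K=Rf_*\mathbb Q_X[2m]$ is perverse, because $f$ is semismall. It is a direct summand of $Rg_*\mathbb Q_{X'}[2m]$, hence of $K'={}^p\cH^0(Rg_*\mathbb Q_{X'}[2m])$. By Saito's theorem for projective morphisms, \cite[5.3.1]{Sa}, $K'$ is a direct sum of intersection complexes.

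Let $\iota$ be the inclusion of $y$. For an intersection complex, the natural map $H^0\iota^!\to H^0\iota^*$ is bijective: both groups vanish unless the support is $\{y\}$. The map is therefore bijective for $K'$, and for its summand $K$. For $K$ it is the map $H^{2m}_Z(X)\to H^{2m}(Z)=H^{2m}_Z(X)^*$ defined by the intersection form.
\done

\begin{cor}
Let $f:X\to Y$ be a proper holomorphic semismall map from a connected complex manifold of dimension $n$. The intersection form associated with a relevant stratum of dimension $d$, in the sense of \cite[\S3.2]{dCM}, is $(-1)^{(n-d)/2}$-definite.
\end{cor}
\pf
Let $N$ be a small normal slice at a point of the stratum. It is transverse to the stratification, so $f^{-1}(N)\to N$ is a proper semismall map from a manifold of dimension $n-d$. By \cite[Lemma 3.2.5]{dCM}, the form in question is the intersection form of its central fiber. Apply Theorem \ref{index}.
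\done

\end{document}
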